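\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[a4paper,margin=1in]{geometry}

\newtheorem{itheorem}{Theorem}
\newtheorem{icorollary}[itheorem]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\TT{\mathbb T}
\def\sA{\mathscr A}\def\sC{\mathscr C}\def\sD{\mathscr D}\def\sE{\mathscr E}
\def\sH{\mathscr H}\def\sI{\mathscr I}\def\sK{\mathscr K}\def\sL{\mathscr L}
\def\sM{\mathscr M}\def\sN{\mathscr N}\def\sO{\mathscr O}\def\sP{\mathscr P}
\def\sT{\mathscr T}\def\sW{\mathscr W}\def\cR{\mathcal R}\def\fX{\mathfrak X}
\def\fb{\mathfrak b}\def\fd{\mathfrak d}\def\fg{\mathfrak g}\def\fn{\mathfrak n}
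\def\GL{\mathrm{GL}}\def\ad{\operatorname{ad}}\def\alg{\mathrm{alg}}
\def\an{\mathrm{an}}\def\sat{\mathrm{sat}}\def\wt{\operatorname{wt}}
\def\gr{\mathrm{gr}}\def\Fil{\mathrm{Fil}}\def\Hom{\operatorname{Hom}}
\def\coker{\operatorname{coker}}\def\Sp{\operatorname{Sp}}
\def\Sel{\operatorname{Sel}}\def\Fitt{\operatorname{Fitt}}\def\rb{\overline\rho}

\title{The adjoint main conjecture on definite unitary eigenvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the divisor of the $p$-adic adjoint $L$-function, in the sense of Kim and Bella\"iche, on the eigenvariety of a definite unitary group of any rank. Under the Taylor--Wiles hypotheses, and along every generic prime divisor, it is the divisor of the determinant of the trianguline adjoint Selmer complex. This is the main conjecture for the adjoint representation, in the weight variables, for families of arbitrary finite slope. Each side is the ramification divisor of the weight map plus the divisor on which the triangulation degenerates. The second term comes from the Shapovalov form on the automorphic side, and from the canonical bundle of the trianguline variety on the Galois side.
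\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix an odd prime $p$. The Petersson product varies analytically in $p$-adic families of automorphic forms, and the resulting pairing cuts out an ideal sheaf $\sL^{\ad}$ on an eigenvariety. Its local generators are called $p$-adic adjoint $L$-functions. This article finds their zeros, with multiplicities, for definite unitary groups. We describe the zeros in terms of
\begin{enumerate}[label=(\roman*)]
\item the ramification of the weight map and the degeneration of triangulations, and
\item the Selmer group of the adjoint Galois representation.
\end{enumerate}

\subsection{Context}
For ordinary families, both descriptions are classical. Hida showed that adjoint $L$-values measure congruences between cusp forms \cite{Hida81}. An isomorphism $R=\TT$ of complete intersections \cite{Wiles} then identifies the congruence ideal of a family with the characteristic ideal of its adjoint Selmer group; see \cite{Hida16}. The argument uses two features of the ordinary setting. The pairing is perfect, and the local Galois representation is filtered over the whole family.

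Both features are lost in positive slope. Kim and Bella\"iche constructed $\sL^{\ad}$ on the eigencurve and compared it with the ramification of the weight map \cite{Kim,Bel}. Balasubramanyam, Bergdall and Longo \cite{BBL} did this for Hilbert modular forms. They show that, at a very decent classical point, $\sL^{\ad}$ vanishes exactly when the weight map ramifies. They leave open what happens at non-algebraic weights, and what the order of vanishing is \cite[\S7.5]{BBL}. There are parallel constructions for symplectic groups and for Bianchi forms \cite{WuJF,LeeWu}. Beyond the eigencurve, the obstacle has been that one does not know where the pairing degenerates. On the Galois side, the geometry of eigenvarieties at classical points has been analyzed in \cite{Bergdall,Hsu,BHS3}. But on an eigenvariety of higher dimension, the general point of a divisor has non-algebraic weight.

We compute both degenerations in codimension one, and we find that they are equal. Hence the main conjecture holds with no correction factor.

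\subsection{Main results}
Let $F$ be a totally real field and $G$ a definite unitary group in $n\ge2$ variables over $F$, split above $p$. Let $\rb$ be an absolutely irreducible residual representation that is automorphic for $G$, and let $S$ be the set of bad and $p$-adic places. Write $\sE$ for the $\rb$-part of the eigenvariety and $\sW$ for weight space. For $n=2$, the classical points of $\sE$ come from twists of Hilbert modular forms. Precise definitions, and the Taylor--Wiles hypothesis (TW), are in \S\ref{sec:eigen}.

A point of $\sE$ is a pair $x=(\rho,\delta)$. Here $\rho$ is a Galois representation, and $\delta$ consists of characters $\delta_{v,1},\dots,\delta_{v,n}$ of $F_v^\times$ for each $v\mid p$. We use three terms.
\begin{itemize}
\item A \emph{wall} is a hypersurface $\wt_\tau(\delta_{v,i})-\wt_\tau(\delta_{v,j})=m$, where $\tau$ is an embedding of $F_v$, $i<j$ and $m\in\Z$. It is \emph{positive} if $m\ge1$.
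\item The point $x$ is \emph{saturated} if, for each $v\mid p$, the representation $\rho|_{G_{F_v}}$ is trianguline with the parameter $\delta_v$, and this parameter is regular (\S\ref{ss:tri}). Such points form a dense Zariski open subset $\sE^{\sat}$.
\item The point $x$ is \emph{generic} if no ratio $\delta_{v,a}/\delta_{v,b}$ with $a\ne b$ is algebraic, or algebraic times cyclotomic, and if $H^2(F_v,\ad\rho)=0$ for the $v\in S$ not above $p$.
\end{itemize}

Over $\sE^{\sat}$, the triangulation defines a Selmer complex for $\ad\rho$. Its determinant is a section $L^{\alg}$ of a line bundle $\Delta$, and $\Delta$ has a natural extension beyond $\sE^{\sat}$ (\S\ref{ss:selmer}). Let $\fd$ be the Noether different of the weight map. Finally, $\sE$ maps to a trianguline variety $X_v$ for each $v\mid p$. Let $\sI\subseteq\sO_\sE$ be the product of the pullbacks of the reduced ideals of the non-saturated loci of the $X_v$.

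\begin{itheorem}[Theorem \ref{thm:main}]\label{i:main}
Assume (TW). Let $x\in\sE$ be a generic point that is saturated or lies on at most one wall. Then $L^{\alg}$ extends to a neighborhood of $x$, and on it we have equalities of invertible ideals
\[
\sL^{\ad}=(L^{\alg})=\fd\cdot\sI .
\]
\end{itheorem}

A prime divisor of $\sE$ is contained in at most one wall. So Theorem \ref{i:main} gives the main conjecture.

\begin{icorollary}[Corollary \ref{cor:div}]\label{i:div}
Assume (TW). Then $\sL^{\ad}$ and $L^{\alg}$ agree along every prime divisor of $\sE$ that contains a generic point. This includes every prime divisor if $F_v\ne\Q_p$ for all $v\mid p$ and $H^2(F_v,\ad\rb)=0$ for the other $v\in S$.
\end{icorollary}

At a smooth generic point $\sL^{\ad}$ is principal, so this also determines it at such points when they are classical and critical. At a saturated generic point of any weight, $\sL^{\ad}$ vanishes if and only if the weight map ramifies, if and only if the adjoint Selmer group is non-zero (Corollary \ref{cor:points}). These statements answer the analogues, for unitary groups of every rank, of the two questions of \cite{BBL}. The limits of our results are listed in \S\ref{ss:final}.

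\subsection{The two degenerations}
Consider a generic point on exactly one wall, with equation $\kappa=0$, and suppose that it is not saturated. In \S\ref{sec:local} we show that the trianguline variety is smooth there and that $\kappa=\xi y$. The function $\xi$ cuts out the non-saturated locus, and $y$ is the obstruction to being partially de Rham. We construct a local correspondence with the saturated locus by changing a lattice in $D_{\rm dif}$. Comparing its two Jacobians shows that $L^{\alg}$ acquires exactly the factor $\xi$. The equation $\kappa=\xi y$ is the rank one case of the local model of Breuil, Hellmann and Schraen, who treat integral weights \cite{BHS3}. Changes of lattice go back to Berger \cite{Berger}, and Z.~Wu has used them in families \cite{WuZ2}. The underlying set of the non-saturated locus is the subject of \cite{Qian}.

On the automorphic side, the pairing is a completion of the Shapovalov form on a Verma module. Jantzen's sum formula shows that it degenerates only to first order on a wall, and only where a companion point exists (\S\ref{sec:wall}). So $\xi$ kills its cokernel. Related dualities for patched eigenvarieties are studied in \cite{HHS,StrauchWu}.

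It remains to show that the pairing is divisible by $\xi$. This amounts to proving that forms generating a simple highest weight module are partially de Rham. For the wall of a simple root, such results are due to Ding and Z.~Wu \cite{Ding,WuZ1}, and they rest on the density of classical weights in the wall. For the other roots, dominant weights are not dense in the wall. We instead approximate a matrix coefficient by algebraic functions whose weights lie on a \emph{different} wall (Lemma \ref{lem:approx}). We then pass to the Galois side in the way that Dospinescu, Pa\v sk\=unas and Schraen treat infinitesimal characters \cite{DPS}. The result does not need (TW).

\begin{itheorem}[Theorem \ref{thm:coker}]\label{i:coker}
Near a generic point on at most one wall, the pairing is a perfect pairing multiplied by a generator of $\sI$.
\end{itheorem}

Hypothesis (TW) enters only in \S\ref{sec:main}, through the patched eigenvariety of \cite{BHS1,BHS2}.

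\subsection{Notations}
The coefficient field $L$ is a finite extension of $\Q_p$, which we enlarge when convenient. For a $p$-adic field $K$, write $z^{\mathbf k}=\prod_\tau\tau^{k_\tau}$ for the algebraic characters of $K^\times$, and $\varepsilon$ for the cyclotomic character. Weights are normalized by $\wt_\tau(z^{\mathbf k})=k_\tau$. We write $\cR$ for the Robba ring of $K$ over the base at hand, and $\cR(\eta)$ for the $(\varphi,\Gamma)$-module of a character $\eta$. Fontaine's element $t$ is a unit times $\prod_\tau t_\tau$, and $t_\tau\cR\simeq\cR(\tau)$. See \cite[\S6.2]{KPX}.

We denote a wall by $(\tau,i,j,m)$; the embedding $\tau$ determines $v$. Given the wall, we put
\[
\kappa=\wt_\tau(\delta_i)-\wt_\tau(\delta_j)-m,\qquad
\delta'_i=\delta_i\tau^{-m},\qquad \delta'_j=\delta_j\tau^{m},
\]
and we let $\delta'$ agree with $\delta$ in its other entries. A point on no wall is called \emph{very general}. We often use Baire's theorem in the following form: in a reduced rigid space, the complement of countably many nowhere dense closed analytic subsets is Zariski dense in every affinoid. The tangent bundle of a smooth space $X$ is $\sT_X$.

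\section{The eigenvariety and its adjoint $L$-ideal}\label{sec:eigen}

In this section we construct the pairing and the sheaf $\sL^{\ad}$, following the pattern of \cite{BBL,WuJF}.

\subsection{Automorphic data}
Let $E$ be a CM quadratic extension of $F$, and let $G$ be a unitary group in $n$ variables for $E/F$ that is compact at infinity. Let $S$ be a finite set of finite places of $F$, split in $E$ and containing those above $p$. For $v\in S$, a choice of place of $E$ above $v$ identifies $G(F_v)$ with $\GL_n(F_v)$. Fix a tame level $K^p=\prod K_v$ that is hyperspecial outside $S$, and put
\[
Y=G(F)\backslash G(\mathbb A_{F,f})/K^p,\qquad \Pi=C^0(Y,L).
\]
We assume that $K^p$ is so small that $\prod_{v\mid p}\GL_n(\sO_v)$ acts freely on $Y$.

Fix an absolutely irreducible $\rb:G_E\to\GL_n(\overline{\mathbb F}_p)$ whose Hecke eigensystem cuts out a non-zero direct summand $\Pi_{\rb}$ of $\Pi$. Let $R$ be the universal ring for conjugate self-dual deformations of $\rb$ that are unramified outside $S$, as in \cite[\S2]{CHT}. It acts on $\Pi_{\rb}$. Write $\fX_S$ for its rigid generic fiber. For $v\in S$, write $\fX_v$ for the generic fiber of the framed deformation ring of $\rb|_{G_{F_v}}$. A choice of basis for the universal deformation gives maps $\fX_S\to\fX_v$. The following is the hypothesis of \cite{BHS2}.
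\begin{itemize}
\item[(TW)] The extension $E/F$ is unramified, and $G$ is quasi-split, at all finite places. The group $\rb(G_{E(\zeta_p)})$ is adequate, and $\zeta_p\notin\overline E^{\ker\ad\rb}$.
\end{itemize}

\subsection{The pairing}
Let $T$, $N$ and $\overline N$ be the diagonal, upper unipotent and lower unipotent subgroups of $\prod_{v\mid p}\GL_n(F_v)$. A subscript $0$ denotes integral points, and $\overline N_r$ consists of the elements congruent to $1$ modulo $p^r$. Put $\fg=\prod_\tau\mathfrak{gl}_n(L)$. Weight space $\sW$ is the character space of $T_0$. For $\lambda\in\sW$ with derivative $(\lambda_{\tau,a})$, put $h_{\tau,a}=\lambda_{\tau,a}-(a-1)$. The wall $(\tau,i,j,m)$ in $\sW$ is given by $h_{\tau,i}-h_{\tau,j}=m$.

Let $\Omega=\Sp A\subseteq\sW$ be a connected affinoid open, with universal character $\lambda$. Choose $r\geq 1$ so that $\lambda$ is analytic on the elements of $T_0$ congruent to $1$ modulo $p^r$. On the group $I=\overline N_rT_0N_0$ define
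\[
f_\lambda(\bar u\,d\,u)=\lambda(d),
\]
and extend $f_\lambda$ by zero. Let $\sA^+$ be the Banach module of functions $f:Y\to A$ such that $f(sdu)=\lambda(d)f(s)$ for $du\in T_0N_0$, and such that $\bar u\mapsto f(s\bar u)$ is rigid analytic on $\overline N_r$ for each $s$. Let $\sA^-$ consist of the $f$ such that $f(sd\bar u)=\lambda(d)^{-1}f(s)$ for $d\bar u\in T_0\overline N_r$, and such that each $u\mapsto f(su)$ is rigid analytic on $N_0$. Analyticity refers to $\Z_p$-linear coordinates on the matrix entries. Write $\sD^\pm$ for the continuous $A$-duals.

For $d\in T$ with $dN_0d^{-1}\subseteq N_0$, define $U_d$ on $\sA^+$ and $\sA^-$ by averaging
\[
f(sud)\ \text{ over }u\in N_0/dN_0d^{-1},\qquad\text{and}\qquad f(s\bar ud^{-1})\ \text{ over }\bar u\in\overline N_r/d^{-1}\overline N_rd,
\]
respectively. The two indices are equal. A tame Hecke operator $[K^pgK^p]$ acts as usual on $\sA^+$, and through $[K^pg^{-1}K^p]$ on $\sA^-$. Now consider the kernel
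\[
k(s,s')=\sum_{\gamma\in G(F)}(1_{K^p}\otimes f_\lambda)(s'^{-1}\gamma s).
\]
It vanishes unless $s$ and $s'$ lie in the same $I$-orbit, and $k(s\bar u,su)=f_\lambda(u^{-1}\bar u)$. The leading principal minors of $u^{-1}\bar u$ are $1$ modulo $p^r$, so $k\in\sA^+\widehat\otimes_A\sA^-$. We obtain a pairing and a map
\[
[\mu,\nu]=(\mu\otimes\nu)(k),\qquad \alpha:\sD^-\longrightarrow\sA^+,\quad \alpha(\nu)=(1\otimes\nu)(k).
\]

\begin{lemma}
The map $\alpha$ is Hecke equivariant.
\end{lemma}
\begin{proof}
For the tame operators this is clear from the formula for $k$. For $U_d$ we need $\sum_uf_\lambda(gud)=\sum_{\bar u}f_\lambda(d\bar u^{-1}g)$. As functions of $g$, both sides are supported on $\overline N_rT_0d^{-1}N_0$, and both take the value $\lambda(d_0)$ on $\overline N_rd_0d^{-1}N_0$.
\end{proof}

Suppose that $\lambda$ is the highest weight of an algebraic representation. Then $f_\lambda(g)=\langle v^*,gv\rangle$ for a highest weight vector $v$, and $k(sg,sg')=\langle g'v^*,gv\rangle$. So in classical weights the pairing factors through classical forms, and there it is the Petersson product.

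Choose representatives for the $I$-orbits in $Y$, and give a matrix entry in position $(a,b)$ the degree $|a-b|$. Then $\sA^\pm$ is a completed orthogonal direct sum of finite free homogeneous pieces. Write $M(\lambda)$ for the Verma module whose highest weight is the derivative of $\lambda$.

\begin{lemma}\label{lem:shap}
The pairing respects the orbits and the degrees. On each orbit and in each degree, it is the Shapovalov form on the corresponding graded piece of $M(\lambda)$.
\end{lemma}
\begin{proof}
The graded duals of the functions on $\overline N_r$ and on $N_0$ are $U(\overline\fn)$ and $U(\fn)$. The Taylor series of $f_\lambda$ at $1$ is the functional $X\mapsto\langle v^*,Xv\rangle$ on $U(\fg)$, where $v$ is the generator of $M(\lambda)$ and $v^*$ is dual to it. So the kernel $f_\lambda(u^{-1}\bar u)$ pairs $\overline X\in U(\overline\fn)$ and $X\in U(\fn)$ to $\langle v^*,\check X\overline Xv\rangle$, where $\check X$ is the antipode of $X$.
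\end{proof}

\subsection{The sheaf $\sL^{\ad}$}\label{ss:Lad}
For $d=\mathrm{diag}(p^{n-1},\dots,p,1)$ the operator $U_d$ is compact. Suppose that $\sA^+$ and $\sA^-$ have slope decompositions for a common slope bound. Let $M^\pm\subseteq\sD^\pm$ be the duals of the small slope summands. These are finite projective $A$-modules, and $\alpha$ restricts to a map
\[
\alpha:M^-\longrightarrow(M^+)^\vee=\Hom_A(M^+,A).
\]
If $\lambda\in\Omega$ lies on no positive wall, then $M(\lambda)$ is simple. By Lemma \ref{lem:shap}, the fiber $\alpha_\lambda$ and its transpose are then injective. Hence
\begin{equation}\label{eq:bij}
\alpha_\lambda\text{ is bijective if $\lambda$ lies on no positive wall.}
\end{equation}
In particular $\alpha$ is injective, so $M^-$ is a module over the Hecke algebra of $M^+$. These data do not depend on $r$. Indeed, the finite slope parts for $r'>r$ are identified with those for $r$ by inclusion on $\sA^+$ and by the trace from $\overline N_{r'}$ to $\overline N_r$ on $\sA^-$, and this trace carries one kernel to the other.

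Let $\sC$ be the character space of $T$. The $\rb$-parts of the modules $M^+$ glue to a coherent sheaf $\sM^+$ on $\fX_S\times\sC$. It is the dual of Emerton's Jacquet module of $\Pi_{\rb}^{\an}$; see \cite[\S3.10]{Loeffler} and \cite[\S2.4, \S5.2]{BHS1}. The eigenvariety $\sE$ is its scheme-theoretic support. It is reduced \cite[Proposition 3.9]{Chenevier}. As in \cite{BHS1}, we multiply the character of $T$ by a fixed character to obtain the Galois parameter $\delta$, which satisfies $\wt_\tau(\delta_{v,a})=h_{\tau,a}$.

A \emph{good neighborhood} is a connected component $\Sp\TT$ of the part of $\sE$ over $\Omega$ within the slope bound. Each point has a basis of good neighborhoods in which it is alone in its weight fiber. From now on, $M^\pm$ denotes the summand belonging to $\TT$. Let $\mathfrak a$ be the kernel of the multiplication map $\TT\otimes_A\TT\to\TT$.

\begin{definition}
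The \emph{adjoint $L$-ideal} of $\TT$ is generated by the values of the $\TT$-bilinear extension of $[-,-]$ on
\[
(M^+\otimes_A\TT)[\mathfrak a]\times(M^-\otimes_A\TT)[\mathfrak a].
\]
\end{definition}

This is Bella\"iche's definition \cite[\S9.1.3]{Bel}. It commutes with flat base change and with passing to direct factors \cite[\S7.1]{BBL}, so these ideals glue to a sheaf $\sL^{\ad}\subseteq\sO_\sE$.

\begin{lemma}\label{lem:Lideal}
Suppose that $M^+$ and $M^-$ are free over $\TT$, and that $\TT^\vee$ is free over $\TT$ with basis $\mathrm{tr}_0$. Write $[-,-]=\mathrm{tr}_0\circ B$, with $B$ a $\TT$-bilinear form. Then the adjoint $L$-ideal is $\fd$ times the ideal generated by the values of $B$.
\end{lemma}
\begin{proof}
Let $(e_a)$ and $(e_a^*)$ be dual bases of $\TT$ for $\mathrm{tr}_0$. Then $e=\sum e_a\otimes e_a^*$ generates $(\TT\otimes_A\TT)[\mathfrak a]$, so $\sum e_ae_a^*$ generates $\fd$. We have
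\[
[\mu e,\nu e]=\sum_{a,b}\mathrm{tr}_0\bigl(B(\mu,\nu)e_ae_b\bigr)e_a^*e_b^*=B(\mu,\nu)\sum_ae_ae_a^*.\qedhere
\]
\end{proof}

\section{The pairing on a wall}\label{sec:wall}

Fix a positive wall $(\tau,i,j,m)$. We prove one result on the cokernel of $\alpha$ along this wall, and one that will control its image.

\subsection{The cokernel}

\begin{proposition}\label{prop:jantzen}
Suppose that $\lambda\in\Omega$ lies on this wall and on no other.
\begin{enumerate}[label=(\roman*)]
\item As a sheaf on $\fX_S\times\sC$, the module $\coker\alpha_\lambda$ is scheme-theoretically supported on the subspace defined by $(\rho,\delta')\in\sE$.
\item After shrinking $\Omega$ around $\lambda$, the module $\coker\alpha$ is killed by $\kappa$ and is projective over $A/\kappa$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\beta$ be the root $d\mapsto\tau(d_i/d_j)$ and put $\lambda'=\lambda\beta^{-m}$. There is an embedding $M(\lambda')\subseteq M(\lambda)$. Its image is generated by $\vartheta v$, for some $\vartheta\in U(\overline\fn)$ of weight $\beta^{-m}$. Let $M(\lambda)^\bullet$ be the Jantzen filtration. The sum formula \cite[Theorem 5.3]{Humphreys} reads $\sum_{k>0}\operatorname{ch}M(\lambda)^k=\operatorname{ch}M(\lambda')$. Therefore
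\begin{equation}\label{eq:jantzen}
M(\lambda)^1=M(\lambda'),\qquad M(\lambda)^2=0.
\end{equation}

We prove (i). View $W=(M^+_\lambda)^\vee$ as a subspace of $\Pi^{\an}_{\rb}$, on which $\fg$ acts by right derivation. The vector $\vartheta v$ is fixed by $N$. So for $f\in W$ the function $\vartheta f$ is fixed by $N_0$, and $U_d\vartheta f=\beta(d)^{-m}\vartheta U_df$. Thus $\vartheta$ embeds $W/\ker\vartheta$, twisted by $\beta^{-m}$, in the Jacquet module of $\Pi_{\rb}^{\an}$. Hence $W/\ker\vartheta$ has the stated support.

It now suffices to show that $\ker\vartheta$ lies in the image of $\alpha_\lambda$. If $\vartheta f=0$, then the Taylor series of $f$ at each orbit representative is a functional on $M(\lambda)$ that kills $M(\lambda)^1$, the radical of the Shapovalov form. By Lemma \ref{lem:shap}, each homogeneous component of $f$ lies in $\alpha(\sD_\lambda^-)$. So $f$ is in the closure of $\alpha(\sD^-_\lambda)$. Applying the continuous projector onto $W$ puts $f$ in the closure of $\alpha(M_\lambda^-)$, which is finite-dimensional and hence closed.

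We prove (ii). By \eqref{eq:bij} and Baire's theorem, each component of the zero locus of $\det_A\alpha$ lies in a wall. So on a small polydisc around $\lambda$ we have $\det_A\alpha=\kappa^e$ up to a unit. Choose $\lambda_1$ on the wall, and on no other, at which $\dim\coker\alpha_{\lambda_1}$ takes its generic value $e'$ along the wall.

Restrict $\alpha$ to the curve through $\lambda_1$ in the direction of the half sum of the positive roots. This curve is transverse to the wall; let $\epsilon$ be its coordinate. By Lemma \ref{lem:shap} and the vanishing of $M(\lambda_1)^2$, a distribution $\nu$ with $\alpha(\nu)\equiv0\bmod\epsilon^2$ is divisible by $\epsilon$. So the elementary divisors of $\alpha$ on the curve are $1$ and $\epsilon$, which gives $e=e'$.

At the prime $(\kappa)$, the module $\coker\alpha$ thus has length $e$ and needs $e$ generators, so $\kappa$ kills it there. Then $\kappa\alpha^{-1}$ has no poles in codimension one, and hence no poles. Finally, $\coker\alpha$ has projective dimension at most one over $A$. By the Auslander--Buchsbaum formula, it is projective over the regular ring $A/\kappa$.
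\end{proof}

\subsection{Approximation from another wall}
Say that an irreducible algebraic representation \emph{has gap $m$} if its highest weight lies on the wall $(\tau,i,i+1,m)$.

\begin{lemma}\label{lem:approx}
Let $\lambda\in\Omega$ lie on the wall $(\tau,i,j,m)$. Let $\mu$ be a locally analytic distribution on $I$. Suppose that $\mu$ kills every function that is locally a matrix coefficient of a representation with gap $m$. Then $\mu(f_\lambda)=0$.
\end{lemma}
\begin{proof}
Let $H$ be a small principal congruence subgroup. Its cosets in $I$ have the form $\bar uHdu$, and $f_\lambda(\bar u\,g\,du)=\lambda(d)f_\lambda(g)$. The hypothesis on $\mu$ is stable under translation on either side. So we may assume that $\mu$ is a distribution on $H$.

Choose a ball in the dual of the Lie algebra of the torus that contains the integral weights and the derivative of $\lambda$. If $H$ is small enough, then $f_\eta(\bar udu)=\exp\eta(\log d)$ is analytic on $H$ and in $\eta$ on this ball, and it specializes to $f_\lambda$. So it suffices to show that $\mu(f_\eta)=0$ for a set of $\eta$ that is dense in the $\Z_p$-points of the wall. We take the integral $\eta$ whose coordinates $h_a=h_{\tau,a}$ satisfy
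\[
h_i-h_j=m,\qquad h_a<h_j\quad(i<a<j).
\]

Let $\nu$ be the weight that agrees with $\eta$ away from $\tau$, and whose coordinates at $\tau$ are
\[
(h_1,\dots,h_i,\,h_j,\,h_{i+1},\dots,h_{j-1},\,h_{j+1},\dots,h_n).
\]
It lies on the wall $(\tau,i,i+1,m)$. Write $Y_a$ for the negative simple root vectors at $\tau$. For every weight $\nu_1$ on that wall, the fixed vector space $Q=U(\overline\fn)/U(\overline\fn)Y_i^m$ is a quotient $\fg$-module $Q(\nu_1)$ of $M(\nu_1)$. Put
\[
w=Y_{j-1}^{h_j-h_{j-1}}\cdots Y_{i+1}^{h_j-h_{i+1}}\in Q.
\]
It is non-zero by the Poincar\'e--Birkhoff--Witt theorem. Successive applications of the $\mathfrak{sl}_2$-relations show that $w$ is a highest weight vector of weight $\eta$ in $Q(\nu)$. Choose a functional $\phi$ on $Q$, supported on the weight space of $w$, with $\phi(w)=1$. For integral $\nu_1$ on the wall $(\tau,i,i+1,m)$, define
\[
c_{\nu_1}(\exp X)=\sum_{k\ge0}\phi(X^kw)/k!\qquad(\exp X\in H),
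\]
using the action on $Q(\nu_1)$. Integral matrices preserve the integral form of $Q$, and they act on it by polynomials in $\nu_1$ with integral coefficients. So $c_{\nu_1}$ is analytic on $H$, and it depends continuously on $\nu_1$ for the $p$-adic topology. By the choice of $w$ and $\phi$, we have $c_\nu=f_\eta$.

The weight $\nu$ is a $p$-adic limit of dominant weights $\nu_1$ on the same wall whose pairings with all the other simple coroots tend to infinity. For these, the kernel of the map from $Q(\nu_1)$ to its finite-dimensional quotient eventually misses the weight space of $w$. Then $c_{\nu_1}$ is a matrix coefficient of a representation with gap $m$, so $\mu(c_{\nu_1})=0$. In the limit, $\mu(f_\eta)=0$.
\end{proof}

\section{The trianguline variety along a wall}\label{sec:local}

This section is local, and its goal is Theorem \ref{thm:local}. We fix $v\mid p$, write $K=F_v$, and drop $v$ from the notation. Thus $\fX=\fX_v$, and $\sC$ parametrizes $n$-tuples of characters of $K^\times$. Let $D$ be the universal $(\varphi,\Gamma)$-module on $\fX$.

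\subsection{Recollections}\label{ss:tri}
A parameter $\delta$ is \emph{regular} if, for $a\ne b$, the ratio $\delta_a/\delta_b$ is neither $z^{-\mathbf k}$ nor $\varepsilon z^{\mathbf k}$ with $\mathbf k\ge0$. Equivalently, $\cR(\delta_a/\delta_b)$ has no $H^0$ or $H^2$. It is \emph{generic} if the same holds for all integral $\mathbf k$. In that case $H^0(\cR(\delta_a/\delta_b)[1/t])=0$. Hence a filtration with ordered graded pieces $\cR(\delta_a)[1/t]$ is unique when it exists, and so are its deformations inside a given deformation of the module over an Artinian ring.

Let $X^{\sat}\subseteq\fX\times\sC$ be the set of $(\rho,\delta)$ such that $\delta$ is regular and $\rho$ is trianguline with parameter $\delta$. The trianguline variety $X$ is its reduced Zariski closure. We use the following facts from \cite[Th\'eor\`eme 2.6 and its proof]{BHS1}. The space $X$ is equidimensional of dimension $n^2+[K:\Q_p]n(n+1)/2$. The subset $X^{\sat}$ is Zariski open, and it is smooth over $\sC$. Over $X^{\sat}$, the family $D$ has a triangulation $\Fil_\bullet$. Since classical points of small slope are dense, $\sE$ maps to $X$.

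\begin{lemma}\label{lem:limit}
Let $D_1$ be a family of $(\varphi,\Gamma)$-modules over a reduced space with a map $\delta$ to $\sC$. Suppose that $D_1$ is trianguline with regular parameter $\delta$ at a Zariski dense set of points. At a point on at most one wall, either $D_1$ is trianguline with parameter $\delta$, or the wall is positive and $D_1$ is trianguline with parameter $\delta'$.
\end{lemma}
\begin{proof}
By density, the Sen weights of $D_1$ are the weights of $\delta$ everywhere. By \cite[Corollary 6.3.10]{KPX}, locally on a proper birational modification of the base, $D_1[1/t]$ has a filtration with graded pieces $\cR(\delta_a)[1/t]$. Over a dense open set, it comes from a triangulation of $D_1$ with parameter $\delta$. We get maps $\cR(\delta_1\cdots\delta_a)\to\wedge^aD_1[1/t]$ that are non-zero in every fiber. They land in $\wedge^aD_1$ at a dense set of points. They then do so everywhere, because on an annulus $t^{-k}\wedge^aD_1/\wedge^aD_1$ is a product of vector bundles on the base.

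So the induced triangulation of a fiber has a parameter $\delta^*$ with $\delta^*_1\cdots\delta^*_a=\delta_1\cdots\delta_a\,z^{-\mathbf k_a}$ and $\mathbf k_a\ge0$. The weights of $\delta^*$ are a permutation of those of $\delta$. Thus $\delta^*$ is $\delta$ or $\delta'$, and the second case forces $m\ge0$.
\end{proof}

In particular, the very general points of $X$ lie in $X^{\sat}$.

\subsection{A determinant map}\label{ss:psi}
On $X$ or on $\sE$, consider the coherent sheaves
\[
\sP_a=H^0\bigl(\wedge^aD\otimes(\delta_1\cdots\delta_a)^{-1}\bigr)\qquad(0\le a\le n).
\]
They have generic rank one, as one sees at points of sufficiently general weight. Cohomology is locally computed by a complex of vector bundles in degrees $0,1,2$ that commutes with base change \cite[\S4.4]{KPX}. A section of $\sP_a$ with non-zero image in the fiber of $\wedge^aD$ at a point is therefore part of a basis in degree $0$. So it freely generates $\sP_a$ near that point. We call such a section \emph{primitive}. The pullback of a primitive section from $X$ to $\sE$ is primitive.

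Wherever the $\sP_a$ are invertible, put
\[
\gr_a=\cR(\delta_a)\otimes\sP_a\otimes\sP_{a-1}^{-1},\qquad
\sH=\bigotimes_{a>b}\det R\Gamma\bigl(\Hom(\gr_b,\gr_a)\bigr)^{-1}.
\]
Over $X^{\sat}$, the lines $\det\Fil_a$ give primitive sections. So there the $\gr_a$ are the graded pieces of the triangulation. Let $\fb\subseteq\ad D$ be the stabilizer of $\Fil_\bullet$. By regularity, $H^2(\ad D)$, $H^2(\fb)$ and $H^0(\ad D/\fb)$ vanish in each fiber. So $\fX$ is smooth at these points, with tangent space $Z^1(G_K,\ad\rho)$. We have a sequence of vector bundles
\begin{equation}\label{eq:tangent}
0\longrightarrow\sT_X\longrightarrow\sT_\fX\longrightarrow H^1(\ad D/\fb)\longrightarrow0.
\end{equation}
It is a complex because $D$ is triangulated over $X^{\sat}$. It is exact at both ends by the vanishing just noted, and in the middle by a count of dimensions. Put $\sK=\det\sT_\fX\otimes(\det\sT_X)^{-1}$. Then \eqref{eq:tangent} gives an isomorphism
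\[
\psi:\sK\xrightarrow{\ \simeq\ }\sH\qquad\text{over }X^{\sat}.
\]

We need one more object. Let $K_l=K(\mu_{p^l})$, with $l$ large. Over an affinoid $\Sp A$, let $D^+$ be the $\tau$-component of $D^+_{{\rm dif},l}(D)$. It is a projective $(K_l\otimes_{K,\tau}A)[[t]]$-module. The derivative $\nabla$ of the $\Gamma$-action satisfies $\nabla t=t$, and it induces the Sen operator modulo $t$. For $m\ge1$, let $Z_{\tau,m}\subseteq\fX$ be the set of points where the kernel of $\nabla$ on
\[
t^{-m}(\ad D)^+/t^{m+1}(\ad D)^+
\]
has rank at least $n+2$. This set is Zariski closed. It contains every de Rham point with two $\tau$-weights that differ by $m$.

\subsection{The local theorem}

\begin{theorem}\label{thm:local}
Let $x=(\rho,\delta)\in X$, with $\delta$ generic and on exactly one wall $(\tau,i,j,m)$. If $x\in X^{\sat}$ and $m\ge1$, then $(\rho,\delta')\notin X$.

Suppose instead that $x\notin X^{\sat}$. Then $m\ge1$, the spaces $X$ and $\fX$ are smooth at $x$ and $\rho$, and each $\sP_a$ has a primitive section at $x$. Moreover, there are germs $\xi$ on $X$ and $y$ on $\fX$ such that the following hold near $x$.
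\begin{enumerate}[label=(\roman*)]
\item We have $\kappa=\xi y$, and $\xi$ generates the reduced ideal of $X\setminus X^{\sat}$.
\item The subspace $\xi=0$ is the subspace defined by $\kappa=0$ and $(\rho,\delta')\in X$.
\item The function $y$ vanishes on $Z_{\tau,m}$.
\item The map $\psi$ extends to $\xi$ times an isomorphism $\sK\simeq\sH$.
\end{enumerate}
\end{theorem}

\begin{proof}
The parameter $\delta'$ lies only on the wall $(\tau,i,j,-m)$. Suppose $m\ge1$ and $x'=(\rho,\delta')$ lies in $X$. Then Lemma \ref{lem:limit} shows that $x'\in X^{\sat}$. Since the filtration on $D_\rho[1/t]$ is unique, $x\notin X^{\sat}$. This proves the first claim.

Now assume $x\notin X^{\sat}$. By Lemma \ref{lem:limit}, we have $m\ge1$ and $x'\in X^{\sat}$. In particular, $\fX$ is smooth at $\rho$. Let $V=\Sp A$ be a neighborhood of $\rho$, which we shrink as needed. The $\tau$-weights $\wt_\tau(\delta_a)$ of $\rho$ are distinct, so they extend to Sen weights $h_a\in A$. This makes $\kappa=h_i-h_j-m$ a function on $V$. Since $X^{\sat}$ is smooth over $\sC$, the function $\kappa$ is part of a coordinate system on $X$ at $x'$, and also on $V$ at $\rho$.

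\emph{Step 1: the function $y$.} Decompose $t^{-3m}D^+/t^{3m}D^+$ under $\nabla$, grouping the eigenvalues $h_a+k$ by their values at $\rho$. The summand $P$ for the value $h_j(\rho)$ has rank two, with eigenvalues $h_j$ and $h_i-m=h_j+\kappa$. It meets the image of $D^+$ in a line $\ell$, on which $\nabla=h_j$. The image of $D^+$ meets $t^kP$ in $t^k\ell$ for $0\le k<m$, and it contains $t^mP$.

On $\Hom(\ell,P)$, the operator $\nabla$ is nilpotent at $\rho$. After shrinking $V$ and increasing $l$, the formula $\gamma\exp(-\log\varepsilon(\gamma)\nabla)$ defines a semilinear action of $\mathrm{Gal}(K_l/K)$ on this module. Its invariants form a free $A$-module $P_0$ of rank two. Lines in $P_0$ that are stable under $\nabla$ give lines in $P$ that are stable under $\Gamma$. Choose a basis $f,e$ of $P_0$, with $f$ corresponding to $\ell$, and define $y\in A$ by
\[
\nabla f=0,\qquad\nabla e=\kappa e+yf.
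\]

At any point of $V$, the kernel of $\nabla$ on $t^{-m}(\ad D)^+/t^{m+1}(\ad D)^+$ lies in the summand whose eigenvalues vanish at $\rho$. This summand is the direct sum of $\mathrm{End}(P)$ and $n-2$ lines. So the kernel has rank $n+2$ only if $\nabla$ is a scalar on $P$. This proves (iii).

\emph{Step 2: changing the lattice.} Let $\widehat V\subseteq\mathbb P(P_0)$ parametrize the lines $\ell'$ on which $\nabla=\kappa$. The projection $\pi:\widehat V\to V$ is proper, and it is an isomorphism where $\kappa\ne0$. Let $\widetilde V$ be the germ of $\widehat V$ at $(\rho,\ell)$. Writing $\ell'$ as the span of $f+\xi e$, we find that
\[
\widetilde V=\{\kappa=\xi y\}\subseteq V\times\mathbb A^1 .
\]
Since $\kappa$ is a coordinate, $\widetilde V$ is smooth, $\xi$ is a coordinate on it, and the Jacobian of $\pi$ is $y$ times a unit.

Over $\widehat V$, replace $t^k\ell$ by $t^k\ell'$ for $0\le k<m$, and keep the other summands of the image of $D^+$. This gives a $\Gamma$-stable lattice $D'^+$ between $t^mD^+$ and $t^{-m}D^+$, with $t^{-m}D^+/D'^+$ flat over the base. As in \cite[\S II.1]{Berger}, let $D'$ consist of the sections of $t_\tau^{-m}D$ whose localization at each level $l'\ge l$ lies in $K_{l'}\otimes_{K_l} D'^+$. By flatness, $D'$ is a family of $(\varphi,\Gamma)$-modules, and its formation commutes with base change. We have $D'[1/t]=D[1/t]$, and $D'=D$ on the subspace $\ell'=\ell$. The Sen weights of $D'$ are those of $D$, with $h_i$ and $h_j$ replaced by $h_i-m$ and $h_j+m$.

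At the base point of $\widetilde V$ the module $D'$ is \'etale. By \cite[Theorem 0.2]{KL}, it comes from a family of Galois representations near that point. On $\xi=0$ this is the universal family. Lifting its basis gives a map $\iota:\widetilde V\to V$ with $\iota^*D=D'$, which agrees with $\pi$ on $\xi=0$.

Applying Step 1 to $D'$ returns the same space $P$, with $\ell'$ in place of $\ell$ and $-\kappa$ in place of $\kappa$. So the line $\ell$ defines a lift $\tilde\iota:\widetilde V\to\widetilde V$ with $\pi\tilde\iota=\iota$. The map $\tilde\iota$ is the identity on the hypersurface $\ell'=\ell$, and this hypersurface is its own scheme-theoretic preimage. Therefore $\tilde\iota$ is an automorphism of the germ $\widetilde V$.

\emph{Step 3: smoothness.} Let $\widetilde X\subseteq\widetilde V\times\sC$ be the germ defined by $(\iota(\tilde v),\delta')\in X^{\sat}$. The automorphism $\tilde\iota$ identifies it with the germ at $(x',0)$ of
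\begin{equation}\label{eq:model}
\{\kappa=\xi y\}\subseteq X^{\sat}\times\mathbb A^1 .
\end{equation}
So $\widetilde X$ is smooth of dimension $\dim X$, and $\xi$ is a coordinate on it. Over $\widetilde X$, the family $D'$ has a triangulation with parameter $\delta'$. We claim that $\pi:\widetilde X\to\fX\times\sC$ is an isomorphism onto the germ of $X$ at $x$.

We use the following observation. Suppose that a fiber of $D'$, or a pullback to an Artinian ring, has a triangulation with parameter $\delta'$. The induced filtration on $P$ jumps in the positions $i$ and $j$. The $i$-th graded piece of $D'$ has the smaller of the two weights, so $P\cap\Fil_i$ lies in the image of $D'^+$. Hence
\begin{equation}\label{eq:line}
\ell'=P\cap\Fil_i .
\end{equation}
The right side depends only on the filtered module $D[1/t]$.

Consider a tangent vector to $\widetilde X$ that is killed by $\pi$. Along it $D[1/t]$ is constant, and so is its filtration, by genericity. Then $\ell'$ is constant by \eqref{eq:line}, and the vector is zero. So $\pi$ is an immersion.

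Next, let $\widehat X\subseteq\widehat V\times\sC$ be the strict transform of a small neighborhood of $x$ in $X$. It is proper and surjective over that neighborhood. At a very general point, the triangulation of $D$ induces one of $D'$, and the Sen weights force its parameter to be $\delta'$. By Lemma \ref{lem:limit}, $D'$ is then trianguline with parameter $\delta'$ at each point $(x,\ell')$ of $\widehat X$. Apply \eqref{eq:line} to this fiber and to $D_\rho$. Since the filtration on $D_\rho[1/t]$ is unique, we get $\ell'=\ell$.

So $\widehat X$ has just one point over $x$. By properness, the very general points of $X$ near $x$ lie in $\pi(\widetilde X)$. They are dense, and the dimensions agree, so the claim follows.

We now identify $\widetilde X$ with the germ of $X$. Part (ii) holds because $\iota=\pi$ on $\xi=0$. At a point near $x$, the filtration of $D'$ induces a triangulation of $D$ with parameter $(\delta_a'\tau^{k_a})$, where $|k_a|\le m$. The Sen weights force this parameter to be $\delta$ or $\delta'$, and the second case requires $\kappa=0$. By \eqref{eq:line} it also requires $\ell=\ell'$. So the points with $\xi\ne0$ lie in $X^{\sat}$. The converse will follow from (iv), and this will prove (i).

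\emph{Step 4: the determinant.} Let $\gr'_a$, $\sK'$, $\sH'$ and $\psi'$ be the pullbacks of the corresponding objects near $x'$, along the map induced by $\iota$. Take a generator of $\det\Fil_aD'$ on which $\varphi$ and $\Gamma$ act through $\delta'_1\cdots\delta'_a$, and multiply it by $t_\tau^m$ if $i\le a<j$. This gives a map $\cR(\delta_1\cdots\delta_a)\to\wedge^aD[1/t]$ that is non-zero in every fiber. It lands in $\wedge^aD$ at very general points, and so everywhere, as in Lemma \ref{lem:limit}. It is thus a primitive section of $\sP_a$. Consequently
\[
\gr_i=t_\tau^m\gr'_i,\qquad\gr_j=t_\tau^{-m}\gr'_j,\qquad\gr_a=\gr'_a\quad(a\ne i,j).
\]
These equalities give a meromorphic map $c:\sH'\to\sH$.

For a family of characters $\eta$, the cohomology of $\cR(\eta)/t_\tau$ is the $\Gamma$-cohomology of the $\tau$-part of its Sen module \cite[\S3.2]{KPX}. It vanishes where $\wt_\tau\eta\ne0$. Near a zero of $\wt_\tau\eta$, the descent used in Step 1 identifies it with the complex $\sO\xrightarrow{\wt_\tau\eta}\sO$ in degrees $0$ and $1$. So the inclusion $t_\tau\cR(\eta)\subseteq\cR(\eta)$ acts on $(\det R\Gamma)^{-1}$ by $\wt_\tau\eta$ times a unit.

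For $a>b$, the weight of $\delta_a/\delta_b$ is not an integer at $x$ unless $(a,b)=(j,i)$. For that pair, the weight is $-m-\kappa$, and $\Hom(\gr'_i,\gr'_j)=t_\tau^{2m}\Hom(\gr_i,\gr_j)$. Hence, up to units,
\begin{equation}\label{eq:c}
c=\prod_{k=0}^{2m-1}(k-m-\kappa)=\kappa .
\end{equation}

The map $d\iota\circ(d\pi)^{-1}$ induces a meromorphic map $J:\sK\to\sK'$. Up to units, the Jacobian of $\pi$ is $y$ on $\widetilde V$ and $1$ on $\widetilde X$. By \eqref{eq:model}, the Jacobian of $\iota$ is $\tilde\iota^*y$ on both. So $J$ is $y^{-1}$ times an isomorphism.

At a very general point, inverting $t$ does not change $H^1(\ad D/\fb)$, by the computation above. After inverting $t$, the last maps of \eqref{eq:tangent} for $D$ and for $D'$ are both induced by the Kodaira--Spencer map of the family $D[1/t]=D'[1/t]$ on $\widetilde V$. Therefore $\psi=c\circ\psi'\circ J$ at very general points, and so on all of $X^{\sat}$ near $x$. By \eqref{eq:c}, this is $\kappa/y=\xi$ times an isomorphism.
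\end{proof}

\section{The cokernel of the pairing}

We return to the global setting and prove Theorem \ref{i:coker}. This section does not use (TW).

\subsection{The image of $\alpha$ is partially de Rham}

\begin{proposition}\label{prop:dR}
Let $\lambda\in\Omega$ lie on a positive wall $(\tau,i,j,m)$, belonging to the place $v$. If $\phi\in\sO(\fX_v)$ vanishes on $Z_{\tau,m}$, then $\phi$ kills the image of $\alpha_\lambda:M^-_\lambda\to(M^+_\lambda)^\vee$.
\end{proposition}
\begin{proof}
First, the action of $R$ on $\Pi_{\rb}^{\an}$ extends continuously to $\sO(\fX_S)$. To see this, let $H\subseteq I$ be a uniform open subgroup. The dual of the unit ball of $\Pi_{\rb}$ is a finite free $\sO_L[[H]]$-module $P$, on which $R$ acts continuously. The dual of $\Pi^{\an}_{\rb}$ is the inverse limit of the Banach modules $D_s(H)\otimes P$ \cite{ST}. The maximal ideal of $\sO_L[[H]]$ has norm less than one in $D_s(H)$. So on each of these Banach modules, some power of $\mathfrak m_R$ acts with norm at most $|p|$. The action on it therefore extends to an affinoid open of $\fX_S$.

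Suppose that a function in $\Pi_{\rb}$ is locally a matrix coefficient of a representation with gap $m$. Over $\overline L$, it is a sum of Hecke eigenvectors that come from automorphic representations of that weight. Their Galois representations are de Rham at $v$, with two $\tau$-weights that differ by $m$ \cite[Theorem 3.2.3]{CH}. So they lie in $Z_{\tau,m}$, and $\phi$ kills the function.

Let $\mu_0$ be a continuous functional on $\Pi^{\an}_{\rb}$. Let $\mu$ be the distribution on $Y$ obtained by projecting to $\Pi_{\rb}^{\an}$ and then applying $\mu_0\circ\phi$. On each orbit $s'I\simeq I$, it satisfies the hypothesis of Lemma \ref{lem:approx}. So $\mu(k(-,s'))=0$ for all $s'$, and thus $\mu(\alpha(\nu))=0$ for all $\nu\in\sD^-_\lambda$. Since $\mu_0$ is arbitrary, the proposition follows.
\end{proof}

\subsection{The exact cokernel}

\begin{theorem}\label{thm:coker}
Let $x\in\sE$ be a generic point that is saturated or lies on at most one wall. On a small good neighborhood of $x$, the ideal $\sI$ is generated by a non-zero-divisor $\xi$, and
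\[
\alpha(M^-)=\xi\cdot(M^+)^\vee .
\]
If $x=(\rho,\delta)$ is not saturated, then the companion point $(\rho,\delta')$ lies on $\sE$.
\end{theorem}
\begin{proof}
Suppose first that $x$ lies on at most one wall. If it lies on no positive wall, then it is saturated by Lemma \ref{lem:limit}, and $\alpha$ is bijective by \eqref{eq:bij}. If it is saturated and lies on a positive wall, then $(\rho,\delta')\notin\sE$ by Theorem \ref{thm:local}. So $\alpha$ is bijective near $x$, by Proposition \ref{prop:jantzen}(i).

Now let $x$ be non-saturated. Pull back $\xi$ and $y$ from Theorem \ref{thm:local}. They divide $\kappa$, so they are non-zero-divisors on $\TT$ and on $(M^+)^\vee$. By part (i) of that theorem, $\xi$ generates $\sI$.

The space $\fX_v$ is quasi-Stein, so the ideal sheaf of $Z_{\tau,m}$ is generated by global functions. By Theorem \ref{thm:local}(iii) and Proposition \ref{prop:dR}, the map $y\alpha$ vanishes in every weight on the wall. The ring $A/\kappa$ is reduced, so
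\[
y\,\alpha(M^-)\subseteq\kappa(M^+)^\vee=\xi y(M^+)^\vee .
\]
Cancelling $y$ gives $\alpha(M^-)\subseteq\xi(M^+)^\vee$.

For the other inclusion, let $\lambda\in\Omega$ lie on the wall and on no other. By Proposition \ref{prop:jantzen}(i) and Theorem \ref{thm:local}(ii), the function $\xi$ kills $\coker\alpha_\lambda$. Such $\lambda$ are dense in the wall, and $\coker\alpha$ is projective over $A/\kappa$ by Proposition \ref{prop:jantzen}(ii). So $\xi$ kills $\coker\alpha$, which proves the equality. Since $\xi(x)=0$, the cokernel is non-zero at $x$. The last assertion now follows from Proposition \ref{prop:jantzen}(i).

Finally, let $x$ be any saturated generic point. The support of $\coker\alpha$ has pure codimension one, since this module is torsion and has projective dimension at most one over $A$. If the support contained $x$, it would contain a prime divisor through $x$. The non-generic points form a countable union of closed analytic subsets. So by Baire's theorem, this divisor would contain a saturated generic point on at most one wall. That contradicts the first paragraph.
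\end{proof}

\section{The adjoint Selmer complex and the main conjecture}\label{sec:main}

\subsection{The algebraic $p$-adic $L$-function}\label{ss:selmer}
Let $G_{F,S}$ be the Galois group over $F$ of the maximal extension of $E$ that is unramified outside $S$. The polarization extends $\ad\rho$ to a representation of $G_{F,S}$. It has no invariants, and each complex conjugation fixes a subspace of dimension $n(n-1)/2$; see \cite[\S2.1]{CHT} and \cite{BC}. So $R\Gamma(G_{F,S},\ad\rho)$ is a perfect complex on $\sE$, in degrees $1$ and $2$, with
\begin{equation}\label{eq:euler}
h^1-h^2=[F:\Q]\,n(n+1)/2 .
\end{equation}
We refer to \cite{Pottharst} for Galois cohomology and Selmer complexes in families.

Over $\sE^{\sat}$ we impose Greenberg's local condition at each $v\mid p$. We have $H^1(\fb_v)\subseteq H^1(F_v,\ad\rho)$, and the diagonal entries give a surjection
\[
H^1(\fb_v)\longrightarrow H^1(\cR^n)=\Hom(F_v^\times,\sO_\sE)^n\longrightarrow\Hom(\sO_v^\times,\sO_\sE)^n .
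\]
Let $H^1_{\rm Gr}$ be its kernel, and put $\sN_v=H^1(F_v,\ad\rho)/H^1_{\rm Gr}$. This is a vector bundle of rank $[F_v:\Q_p]n(n+1)/2$. It is an extension of $H^1(\ad D_v/\fb_v)$ by a constant bundle, so $\det\sN_v\simeq\sH_v$, canonically up to $L^\times$. The \emph{adjoint Selmer complex} is
\[
C=\mathrm{Cone}\Bigl(R\Gamma(G_{F,S},\ad\rho)\longrightarrow\bigoplus_{v\mid p}\sN_v[-1]\Bigr)[-1].
\]
At a point $x$, its first cohomology group is the Selmer group $\Sel(x)$ of classes that lie in $H^1_{\rm Gr}$ above $p$. If $x$ is generic, these classes are automatically unramified at the other places of $S$, by the local Euler characteristic formula.

By \eqref{eq:euler}, $C$ is locally a map between two vector bundles of equal rank, in degrees $1$ and $2$.

\begin{definition}
Let
\[
\Delta=\det R\Gamma(G_{F,S},\ad\rho)\otimes\bigotimes_{v\mid p}\sH_v .
\]
It is a line bundle on the open subset of $\sE$ where the sheaves $\sP_a$ are invertible, and it restricts to $\det C$ on $\sE^{\sat}$. The \emph{algebraic $p$-adic $L$-function} $L^{\alg}\in H^0(\sE^{\sat},\Delta)$ is the determinant of the differential of $C$.
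\end{definition}

Thus $L^{\alg}$ generates the Fitting ideal of $H^2(C)$. On the normal locus of $\sE^{\sat}$, its divisor is the characteristic divisor of $H^2(C)$.

\subsection{The input from patching}

\begin{proposition}\label{prop:patch}
Assume (TW). Let $x\in\sE$. Suppose that $X_v$ is smooth at the image of $x$ for $v\mid p$, and that $\fX_v$ is smooth at the image of $x$ for the other $v\in S$. Then, near $x$, the sheaf $\sM^+$ is locally free, $\sE$ is a local complete intersection, and
\begin{equation}\label{eq:RT}
\sE=\fX_S\times_{\prod_{v\mid p}\fX_v}\prod_{v\mid p}X_v .
\end{equation}
\end{proposition}
\begin{proof}
We recall the results of \cite[\S3.2, Corollaire 3.20, Th\'eor\`eme 3.21, \S4.1]{BHS1} and \cite[Lemma 3.8]{BHS2}. Patching produces a power series ring $R_\infty$ in $g$ variables over the product of the framed local deformation rings at $S$. It also produces an ideal $(y_1,\dots,y_q)$ of $R_\infty$, a surjection $R_\infty/(y_1,\dots,y_q)\to R$, and a coherent sheaf $\sM_\infty$ on
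\[
X_\infty=\prod_{v\in S,\,v\nmid p}\fX_v\times\prod_{v\mid p}X_v\times\mathbb U^g ,
\]
where $\mathbb U$ is the open unit disc. The space $X_\infty$ has dimension $q+\dim\sW$. The sheaf $\sM_\infty$ is Cohen--Macaulay, its support is a union of irreducible components, and $\sM_\infty/(y_1,\dots,y_q)=\sM^+$.

By hypothesis $X_\infty$ is smooth at $x$, so $\sM_\infty$ is free of positive rank near $x$. Hence $\sM^+$ is free on the subspace $y_1=\dots=y_q=0$, and this subspace is $\sE$. It is a complete intersection, by its dimension. The right side of \eqref{eq:RT} contains $\sE$ and is contained in this subspace, so all three are equal.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Assume (TW). Let $x\in\sE$ be a generic point that is saturated or lies on at most one wall. Then $\Delta$ is defined near $x$, the section $L^{\alg}$ extends to a neighborhood of $x$, and on it
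\[
\sL^{\ad}=(L^{\alg})=\fd\cdot\sI .
\]
These ideals are invertible.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:limit} and Theorem \ref{thm:local}, each $X_v$ is smooth at $x$ and the $\sP_a$ have primitive sections. So $\Delta$ is defined near $x$, and each $\sH_v$ is pulled back from $X_v$. Genericity makes the remaining $\fX_v$ smooth, so Proposition \ref{prop:patch} applies. Let $\Sp\TT$ be a small good neighborhood of $x$, and let $\xi$ generate $\sI$ on it. Then $\TT$ is a finite flat complete intersection over $A$. So we may assume that $\TT^\vee$ is free over $\TT$, and Tate's theorem \cite[Appendix]{MR} gives
\begin{equation}\label{eq:tate}
\fd=\Fitt_0(\Omega^1_{\TT/A}).
\end{equation}

We begin with the automorphic side. The module $M^+$ is free, and hence so is $(M^+)^\vee$. By Theorem \ref{thm:coker}, the map $\xi^{-1}\alpha$ is an isomorphism $M^-\simeq(M^+)^\vee$. So the form $B$ of Lemma \ref{lem:Lideal} is $\xi$ times a perfect form, and $\sL^{\ad}=\xi\fd$.

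For the Galois side, let $\sW_v$ be the factor of $\sW$ at $v$. Consider the complexes of free $\TT$-modules
\[
U_v=\bigl[\ad\rho\longrightarrow\sT_{X_v}\longrightarrow\sT_{\sW_v}\bigr]
\]
in degrees $0,1,2$, where the first map is the derivative of conjugation. Since $H^2(F_v,\ad\rho)=0$, the complex $R\Gamma(F_v,\ad\rho)$ is $[\ad\rho\to\sT_{\fX_v}]$, and $U_v$ maps to it. Let $C^X$ be the Selmer complex with the local conditions $U_v$ for $v\mid p$. The cone of $U_v\to R\Gamma(F_v,\ad\rho)$ is
\begin{equation}\label{eq:cone}
\bigl[\sT_{X_v}\longrightarrow\sT_{\fX_v}\oplus\sT_{\sW_v}\bigr],
\end{equation}
in degrees $0$ and $1$. By \eqref{eq:tangent}, this is $\sN_v[-1]$ over the saturated locus. So $C^X$ extends $C$, and
\[
\det C^X=\det R\Gamma(G_{F,S},\ad\rho)\otimes\bigotimes_{v\mid p}\sK_v .
\]
Over $\sE^{\sat}$, the isomorphism $\det C^X\simeq\Delta$ is induced by the maps $\psi_v$. By Theorem \ref{thm:local}(iv), it extends to $\xi$ times an isomorphism.

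Let $Q$ be a finite $\TT$-module. We have $H^0(C^X\otimes Q)=0$. An element of $H^1(C^X\otimes Q)$ is a cocycle of $G_{F,S}$ with values in $\ad\rho\otimes Q$, together with lifts of its restrictions to $\sT_{X_v}\otimes Q$ that map to zero in $\sT_{\sW_v}\otimes Q$, taken up to simultaneous conjugation. By \eqref{eq:RT}, this says that
\[
H^1(C^X\otimes Q)=\mathrm{Der}_A(\TT,Q),
\]
functorially in $Q$. By \eqref{eq:euler} and \eqref{eq:cone}, we may represent $C^X$ by a square matrix $\Phi$ in degrees $1$ and $2$. The last display identifies the cokernel of the transpose of $\Phi$ with $\Omega^1_{\TT/A}$. So $\det\Phi$ generates $\fd$, by \eqref{eq:tate}.

Hence $L^{\alg}$ extends, and it generates $\xi\fd$. This ideal is invertible because $\TT$ is reduced, and so generically \'etale over $A$.
\end{proof}

\begin{corollary}\label{cor:div}
Assume (TW), and let $Z\subseteq\sE$ be a prime divisor that contains a generic point. Then $\sL^{\ad}=(L^{\alg})=\fd\cdot\sI$ in a neighborhood of a Zariski dense set of points of $Z$. The hypothesis on $Z$ always holds if $F_v\ne\Q_p$ for all $v\mid p$ and $H^2(F_v,\ad\rb)=0$ for the other $v\in S$.
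\end{corollary}
\begin{proof}
The weight map is locally finite, and two distinct walls meet in codimension at least two. So $Z$ is contained in at most one wall. By Baire's theorem, the generic points on at most one wall are dense in $Z$, and Theorem \ref{thm:main} applies to them.

If $F_v\ne\Q_p$, then a parameter that is not generic at $v$ lies on at least two walls. If $H^2(F_v,\ad\rb)=0$, then $H^2(F_v,\ad\rho)=0$ for every lift $\rho$. This gives the last claim.
\end{proof}

\begin{corollary}\label{cor:points}
Assume (TW), and let $x\in\sE$ be generic.
\begin{enumerate}[label=(\roman*)]
\item If $\sE$ is smooth at $x$, then $\sL^{\ad}$ is principal at $x$. So it is determined there by Corollary \ref{cor:div}.
\item If $x$ is saturated, then $\sL^{\ad}$ vanishes at $x$ if and only if the weight map ramifies at $x$, if and only if $\Sel(x)\ne0$. The order of vanishing is at least $\dim\Sel(x)$.
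\end{enumerate}
\end{corollary}
\begin{proof}
In case (i), the modules $M^\pm$ and $\TT^\vee$ are maximal Cohen--Macaulay over a regular ring, and hence free near $x$. By Theorem \ref{thm:coker}, the matrix of $B$ is a scalar times an invertible matrix along each prime divisor through $x$. The local ring is factorial, so the same is true at $x$. Now apply Lemma \ref{lem:Lideal}.

In case (ii), the ideal $\sL^{\ad}=\fd$ is generated by the determinant of a matrix whose kernel at $x$ is $\Sel(x)$.
\end{proof}

\subsection{Final remarks}\label{ss:final}

\begin{remark}
The formula $\sL^{\ad}=\fd\cdot\sI$ is consistent with Bella\"iche's result on the eigencurve. At a smooth critical point of ramification index $e$, the function $\kappa$ has order $e$. The function $y$ is a uniformizer, because there are no de Rham tangent vectors. So $\fd$ and $\xi$ each have order $e-1$. The total $2e-2$ is the order found in \cite[Theorem 9.4.8]{Bel}.
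\end{remark}

\begin{remark}
One divisibility does not need (TW). Without it, $\sE$ is still a closed subspace of the right side of \eqref{eq:RT}, so $\det\Phi\in\Fitt_0(\Omega^1_{\TT/A})$. If $x$ is as in Theorem \ref{thm:main} and $\sE$ is smooth at $x$, the same proof shows that $\sL^{\ad}=\fd\cdot\sI$ and that this ideal contains $L^{\alg}$.
\end{remark}

\begin{remark}
Our results have four limits.
\begin{enumerate}[label=(\alph*)]
\item They concern the weight variables, with $p$ inverted. There is no cyclotomic variable. What $\sL^{\ad}$ interpolates is the Petersson product on $G$, and we prove no period relation comparing it with complex $L$-values.
\item We say nothing about divisors that consist of non-generic points, such as level-raising divisors or families that are Steinberg at a place with $F_v=\Q_p$.
\item We work on definite groups, and so we do not treat the sheaves of \cite{BBL} themselves. These come from the compactly supported cohomology of Hilbert modular varieties.
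\item We do not decide which classical points are critical. For modular forms this is the question of Coleman and Greenberg, whether local splitting implies complex multiplication.
\end{enumerate}
\end{remark}

\end{document}
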